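# Persistent exceptional minimal sets of holomorphic foliations on projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large dimension and every degree $d\ge2$, we construct a nonempty open set of holomorphic foliations by curves on $\mathbb P^n$ having a leaf that accumulates on no singular point. The quadratic Jouanolou foliation on $\mathbb P^{40}$ lies in such a set. We also show, in every degree $d\ge 2$, that generic density of leaves fails for all $n\ge3$ and that generic unique ergodicity fails for all $n\ge5$.

## 1. Introduction

A homogeneous polynomial vector field $V$ of degree $d\ge2$ on $\mathbb C^{n+1}$ defines a foliation by curves on $\mathbb P^n$, singular where $V(z)\in\mathbb Cz$. Let $\operatorname{Fol}(n,d)$ be the space of such foliations with finite singular set, with the coefficient topology. Every neighbourhood of any field $V$ gives a nonempty open subset of $\operatorname{Fol}(n,d)$.

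An *exceptional minimal set* is a minimal nonempty compact union of leaves contained in the regular locus. It is never a compact leaf, because the normal bundle of such a leaf would be flat with determinant $\mathcal O(n+d)$.

The *Jouanolou field* $J_{r,d}$ on $\mathbb C^r$ is
$$z_i'=z_{i-1}^d,\qquad i\in\mathbb Z/r .$$

### Known results

We consider three questions about a generic foliation of $\mathbb P^n$.

**Does every leaf accumulate on a singular point?** This is the minimal set problem, raised for $\mathbb P^2$ by Camacho, Lins Neto and Sad [CLS]; see also [DS]. For foliations of codimension one and $n\ge3$ the answer is always yes (Lins Neto [LN]). For the Jouanolou foliations of $\mathbb P^2$ it is yes, by Camacho and de Figueiredo [CF] for $d\le5$, and by Corrêa and Reis [CR] for all $d$ and all small perturbations. To my knowledge, no open set of foliations with exceptional minimal sets was known on any $\mathbb P^n$.

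**Are the leaves dense?** The conjecture that they are is recorded in the introduction of [FS]. Loray and Rebelo [LR] constructed open sets, for all $n,d\ge2$, on which all leaves are dense. On $\mathbb P^2$, open sets without dense leaves were found by Alvarez and Deroin [AD] for $d=2$ and by Gehlawat [G] for all $d$.

**Is there a unique directed positive $dd^c$-closed current of mass one?** The answer is yes on $\mathbb P^2$ (Fornæss and Sibony [FS]; see [DNS] for Kähler surfaces). In higher dimension, Lequen [Le] proved uniqueness for a class of foliations of $\mathbb P^3$ with an invariant plane. I know of no result for generic foliations when $n\ge3$.

### New results

**Theorem A.**

1. *Let $d\ge2$ and $n\ge14d+12$. Every foliation in a neighbourhood of the Jouanolou foliation of degree $d$ on $\mathbb P^n$ has an exceptional minimal set.*
2. *There is an absolute constant $N_0$ with the following property. For all $d\ge2$, $k\ge1$ and $n+1\ge kN_0$, there is a nonempty open subset of $\operatorname{Fol}(n,d)$ whose members have $k$ disjoint exceptional minimal sets.*

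**Theorem B.** *For all $d\ge2$ and $n\ge3$ there is a nonempty open subset of $\operatorname{Fol}(n,d)$ whose members have no dense leaf and have $\lfloor (n+1)/3\rfloor$ directed positive $dd^c$-closed currents of mass one with disjoint supports. In particular, unique ergodicity fails on an open set whenever $n\ge5$.*

Since these sets are open, the answers are negative whether "generic" refers to category or to measure. I do not settle the minimal set problem in low dimensions, including $\mathbb P^2$, or unique ergodicity for $n=3,4$. The constant $N_0$ is not computed.

### Method

Gehlawat's idea [G] is to study the cyclic field with the degree-matching potential $\sum|z_i|^{d+1}$. The terms of its leafwise derivative have the symmetric moduli $|z_{i-1}z_i|^d$. He uses this to control the critical points in three variables. We use the same potential in many variables, and find a region where the significant terms are aligned, so that there are no critical points at all.

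The region is modelled on the following solution of the infinite chain $z_k'=z_{k-1}^d$, $k\in\mathbb Z$:
$$z_k(t)=d^{\,k/(d-1)+d/(d-1)^2}\exp(d^kt),\qquad \operatorname{Re}t<0 .$$
This is a pulse that travels along the chain as $\operatorname{Re}t\to0$. Its phases follow the map $\zeta\mapsto\zeta^d$, as in Sullivan's solenoid [S]. We show that the pulse survives on a long cycle. As in [AD, Lemma 6.1], subharmonicity of the potential makes the flow expand inside the leaves, and this forces the attractor to contain whole leaves.

The proof of Theorem A is self-contained. Theorem B uses two quoted results, stated in Section 6.

## 2. Expanding returns

We lift leafwise paths to solutions of $\dot z=\rho V(z)$, where $\rho$ is a complex function of real time. A dot denotes the derivative along such a path. A prime or a subscript $t$ denotes the complex derivative along $V$.

Let $\Sigma$ be the abstract disjoint union of finitely many co-oriented real hypersurfaces in the regular locus, transverse to the leaves. The leaves cut $\Sigma$ along curves, which we call *traces*. Fix a continuous Riemannian metric on $\Sigma$; only its restriction to the traces matters.

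An *expanding return* consists of a nonempty compact set $K\subset\Sigma$ and a $C^1$ family of leafwise paths $\gamma_x:[0,1]\to\mathbb P^n$. The path $\gamma_x$ is defined for $x\in\Sigma$ near $K$ and joins $x$ to a point $P(x)\in\Sigma$. We require:

* **(R1)** $P(K)\subset\operatorname{int}_\Sigma K$.
* **(R2)** The paths cross $\Sigma$ positively at both ends, and $(x,s)\mapsto\gamma_x(s)$ has rank two when $x$ is restricted to a trace.
* **(R3)** On $K$, the derivative of $P$ along traces has norm greater than $1$.

**Lemma 1.** *A foliation with an expanding return has an exceptional minimal set contained in $\bigcup_{x\in K}\gamma_x([0,1])$.*

*Proof.* The set $\Omega=\bigcap_kP^k(K)$ is nonempty and compact, lies in $\operatorname{int}K$, and satisfies $P(\Omega)=\Omega$. Choose $\eta>0$ so that, for every $x\in\Omega$, the arc of trace $I(x)$ with centre $x$ and radius $\eta$ lies in $K$.

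By (R3), $I(P(x))\subset P(I(x))$. For each $k$, every $x\in\Omega$ equals $P^k(x')$ for some $x'\in\Omega$, so $I(x)\subset P^k(K)$. Hence $I(x)\subset\Omega$.

Let $X=\bigcup_{x\in\Omega}\gamma_x([0,1])$, a compact set of regular points. By (R2), $X$ contains a leafwise neighbourhood of $\gamma_x(s)$ for $x\in\Omega$ and $0<s<1$. Now let $y=P(x)$ with $x\in\Omega$. The paths arriving from $I(x)$ fill the negative side of the trace near $y$, and the paths leaving $I(y)$ fill the positive side.

Thus $X$ meets each leaf in an open and closed subset, so it is a union of leaves. Zorn's lemma gives a minimal set in $X$. ∎

For the Jouanolou field we construct a set $K_0$ in a hypersurface $\{|z_0/z_{-1}|=\text{const}\}$, co-oriented by increasing $|z_0/z_{-1}|$. We let $K_j$ be its copy with all indices increased by $j$, and take $K=\bigsqcup_jK_j$. We call the return *cyclic* if $P(K_j)\subset K_{j+1}$ and the lifted paths from $K_j$ satisfy

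* **(R4)** $|z_{j+1}(\text{end})|>|z_j(\text{start})|$.

By symmetry it suffices to study paths starting on $K_0$. We write
$$x_i=\frac{z_i'}{z_i}=\frac{z_{i-1}^d}{z_i},\qquad\text{so that}\qquad(\log x_i)'=d\,x_{i-1}-x_i. \tag{1}$$
A point at which two of the $x_i$ differ is regular.

## 3. Long cycles

**Proposition 2.** *If $d\ge2$ and $r\ge14d+13$, then $J_{r,d}$ has a cyclic expanding return.*

### The section

Put
$$m=14d+10,\quad \theta=d^{-10},\quad L=\frac{\log d}{d-1},\quad Y=\frac{24\log d}{d},\quad \lambda=e^{L-Y}.$$
Then $r\ge m+3$, and
$$e^L\le2,\qquad 4\le e^{dL}\le2d,\qquad Y<9,\qquad d^{-12}\le\lambda<1,\qquad \lambda^d\le2d^{-23}.$$
Define
$$q_i=\frac{d\,x_{i-1}}{x_i}=\frac{d\,z_{i-2}^dz_i}{z_{i-1}^{d+1}},\qquad \varepsilon_i=q_i-1,\qquad w=\frac{z_0^{d+1}}{d\,z_{-1}^d}.$$
All $\varepsilon_i$ vanish on the model solution. Since $q_1=z_1/w$, the number $w$ is the value of $z_1$ predicted by the model. From (1),
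$$\varepsilon_i'=x_{i-1}(q_i\varepsilon_{i-1}-d\,\varepsilon_i),\qquad w'=(d-\varepsilon_0)x_0w,\qquad (z_1-w)'=\varepsilon_0x_0w. \tag{2}$$

Let $K_0$ be the set of $[z]$ with $z_{-m},\dots,z_0\ne0$ and
$$|z_0|=\lambda|z_{-1}|,\qquad |\varepsilon_i|\le\theta\ \ (-m+2\le i\le0),\qquad \sum_{i=1}^{r-m-1}|z_i|^d\le|z_{-m}|^d. \tag{3}$$
It is nonempty and compact. Take a point of $K_0$, normalize it by $|z_0|=1$, and put $a=|z_{-m}|$.

The numbers $y_i=L-\log|z_i/z_{i-1}|$ satisfy $y_0=Y$ and $d\,y_{i-1}=y_i+\log|q_i|$. Therefore
$$|y_{-k}-d^{-k}Y|\le\frac{1.01\,\theta}{d-1}\qquad(0\le k<m).$$
We have $\log a=\sum_{k=0}^{m-1}(y_{-k}-L)$, while $mL=14\log d+24L$ and $dY/(d-1)=24L$. So at the initial point
$$0.9\,d^{-14}\le a\le1.1\,d^{-14},\qquad 3.9^{1/d}a\le|z_{-m+1}|\le2.1a,\qquad |z_{-m+2}|\ge a. \tag{4}$$

### The paths

Let $H=\sum|z_i|^{d+1}$ and $f=\log H$. These functions are $C^2$, and
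$$f_t=\frac{d+1}{2H}\sum_iA_i,\qquad A_i=|z_i|^{d-1}\bar z_i\,z_{i-1}^d .$$
We follow the leafwise gradient flow
$$\dot z=\frac{V(z)}{2f_t(z)}, \tag{5}$$
which descends to projective space, until $|z_1|=\lambda|z_0|$. After any positive change of time, $\rho\sum A_i>0$.

Put $N=\big(\sum_{i=2}^{r-m}|z_i|^d\big)^{1/d}$. We make estimates for as long as
$$\begin{gathered}|\varepsilon_i|\le\tfrac32\theta\ \ (-m+2\le i\le 0),\qquad N\le3a,\qquad |z_{-m+1}|\le3a,\\ |z_0|\ge0.9,\qquad |w|\le2|z_0|,\qquad |z_1|\le\lambda|z_0|.\end{gathered} \tag{6}$$
All these inequalities are strict initially. We show that only the last can become an equality.

**Step 1: alignment.** For $-m<i\le0$ we have $A_i=|z_i|^{d+1}x_i$. The arguments of these terms differ by at most $(m-1)\arcsin(3\theta/2)<0.06$. So their sum has modulus at least
$$|A_0|=\frac{|z_0|^{2d+1}}{d|w|}\ge\frac{|z_0|^{2d}}{2d}.$$
Since $N\le3a\le\lambda|z_0|$, the other terms have total modulus at most
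$$|z_0z_1|^d+|z_1|^dN^d+N^{2d}\le3\lambda^d|z_0|^{2d}\le12\,d^{-22}|A_0|.$$
Thus $f_t\ne0$, and $X_i=\rho x_i$ satisfies $|\arg X_i|\le0.1$ for $-m<i\le0$. In particular, these $|z_i|$ increase.

From now on we use the time $\sigma=\log|z_0|\ge0$. Then $\operatorname{Re}X_0=1$ and $|X_i|\le|X_0|\le1.01$. Also $|X_{-1}|<0.6$, so the flow crosses the section positively at $K_0$. The path consists of regular points because $x_{-1}\neq x_0$.

Let $-m+3\le i\le0$. At a time when $|\varepsilon_i|=\theta$, (2) gives
$$|\varepsilon_i|^{\displaystyle\cdot}\le\theta|X_{i-1}|\big(\tfrac32(1+\theta)-d\cos0.1\big)<0.$$
Hence $|\varepsilon_i|<\theta$ for these $i$ and all $\sigma>0$.

**Step 2: the next coordinate.** By (2),
$$\big|(\log|w|)^{\displaystyle\cdot}-d\big|\le2\theta,\qquad |w(0)|=\lambda e^{-(d-1)Y}\le2d^{-24}. \tag{7}$$
Integrating the last identity of (2), and using $|z_1(0)|\le a$, gives
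$$|z_1-w|\le1.2\,d^{-14}+0.6\,\theta|w|. \tag{8}$$
As $1.2\,d^{-14}\le0.3\lambda$, it follows that $|w|\le1.31\lambda e^\sigma<2|z_0|$. Comparison with (7) gives $(d-1)(\sigma-Y)\le\log1.31+2\theta\sigma$. Hence
$$\sigma<10,\qquad (d-1)(\sigma-Y)\le0.3. \tag{9}$$

**Step 3: the small coordinates.** By (7) and (9),
$$|\rho|=d\,|X_0|\,|w|\,e^{-d\sigma}\le3d^{-23}.$$
Integrating in $\sigma$, we get
$$\int(3a)^d|\rho|\le a\,d^{-23},\qquad \int|z_1|^d|\rho|\le3d^{-24}e^{dL}e^{d(\sigma-Y)}\le11\,d^{-23}.$$
Since $\dot N\le(|z_1|^d+N^d)|\rho|$, this yields
$$N\le2^{1/d}a+12\,d^{-23}<3a.$$
Each of $z_{-m},z_{-m+1},z_{-m+2}$ has speed at most $(3a)^d|\rho|$, so it moves by at most $a\,d^{-23}$. By (4), $q_{-m+2}$ then moves by less than $\theta/4$, and $|z_{-m+1}|<3a$. Moreover,
$$|z_{-m+1}|-N\ge(3.9^{1/d}-2^{1/d})a-13\,d^{-23}\ge0.6\,d^{-15}-13\,d^{-23}>0. \tag{10}$$

So all inequalities in (6) except the last stay strict. The path stays in a compact set on which $f_t$ and $z_{-m},\dots,z_0$ do not vanish. By (9) it reaches $|z_1|=\lambda|z_0|$.

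**Step 4: the endpoint.** At that time (8) gives $|w|\ge0.69\lambda e^\sigma$. Then (7) gives $(d-1)(\sigma-Y)\ge-0.4$. Hence $|z_1|=e^{L+\sigma-Y}>1$, which is (R4). It follows that $|w|\ge0.69$, and by (8),
$$|\varepsilon_1|\le0.6\,\theta+2d^{-14}<\theta .$$
Together with Step 1 and (10), this says that the endpoint satisfies (3) with indices increased by one and with strict inequalities. This proves (R1). Property (R2) holds because the paths are orbits of one $C^1$ flow that crosses every $K_j$ positively.

**Step 5: expansion.** Let $W$ be the real field (5). In a complex time coordinate, $W=\nabla f/|\nabla f|^2$. The leafwise form $\beta=*df$ is well defined on the projective leaves, since the values of $f$ on two lifts differ by a constant. Its kernel is $\mathbb RW$, and
$$\mathcal L_W\beta=\iota_W\,d\beta=\frac{f_{t\bar t}}{|f_t|^2}\,\beta .$$
Now $4f_{t\bar t}/(d+1)^2$ is the variance of the $x_i$ with weights $|z_i|^{d+1}/H$. Therefore
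$$f_{t\bar t}\ge\frac{(d+1)^2}{4H^2}|z_0z_{-1}|^{d+1}|x_0-x_{-1}|^2>0 .$$
By continuity this also holds where other coordinates vanish. So $P$ strictly expands the metric $|\beta|$ on traces. This proves (R3) and Proposition 2. ∎

## 4. Large degree in a fixed dimension

**Proposition 3.** *There are integers $r$ and $d_0$ such that $J_{r,d}$ has a cyclic expanding return for every $d\ge d_0$.*

In this regime the $x_i$ are no longer aligned. Instead their moduli are well separated.

We choose a small absolute constant $\theta$, unrelated to that of Section 3. We then choose $r$ so that
$$b:=(r-5)\log(1/\theta)\ge\theta^{-4},$$
and finally take $d$ large. The constants $C$ and those in $O(\cdot)$ are absolute. The symbol $o(1)$ refers to $d\to\infty$ with $\theta,r$ fixed, uniformly in the initial point.

We use the indices $1,\dots,r$, so $z_0=z_r$, and put
$$h_i=(z_i/z_{i-1})^d,\qquad \nu_i=x_i/x_{i-1}=h_{i-1}z_{i-1}/z_i .$$

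### The section

Let $\varphi_i\in(-\pi,\pi]$ be the argument of $\nu_i$ for $4\le i\le r$, and let $\varphi_{r+1}=0$. Put
$$\Lambda_i=\sum_{k=i}^{r+1}8^{\,i-k}|\varphi_k|,\qquad M_i=\log|\nu_i|-3\Lambda_i,\qquad \Theta_i=|\varphi_i|+\frac{3\Lambda_{i+1}}{|\nu_i|}.$$
Let $K_0$ be the set of points with nonzero coordinates such that
$$|h_r|=\theta,\qquad |h_1|\le\theta^{r-4},\qquad \big|\log|z_i/z_r|\big|\le\frac{r-i}{\sqrt d}\quad(1\le i<r), \tag{11}$$
$$M_i\ge\log(1/\theta)+2^{\,i-r+1},\qquad \Theta_i\le2-2^{\,i-r-2}\qquad(4\le i\le r). \tag{12}$$
This set is compact. For large $d$ it contains the point with positive coordinates given by $h_r=\theta$ and $h_2=\dots=h_{r-1}=e^3/\theta$.

### The paths

Take a point of $K_0$ with $|z_r|=1$. Let $c$ and $\xi$ be the values of $z_1$ and $z_rh_r/|z_rh_r|$ there. We move in the leaf so that $z_1$ follows the ray
$$z_1=c+\tau\xi,\qquad\tau\ge0, \tag{13}$$
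and stop when $|h_1|=\theta$.

Put $u_i=d\,\rho\,x_i$, the logarithmic derivative of $z_i^d$ along the path. Choose the time $s$ so that $|u_r|=1$. Then
$$u_r(0)=1,\qquad v:=\dot\tau=|z_rh_r|/d,\qquad v(0)=\theta/d .$$

Define
$$U_2=0,\qquad U_3=u_3\,(z_2(0)/z_2)^d,\qquad U_i=u_i\quad(4\le i\le r).$$
Along the path we use the modified quantities $\nu_4=U_4/U_3$ and $\varphi_{r+1}=-\arg u_r$, also in the definitions of $\varphi_4,\Lambda_i,M_i,\Theta_i$. They agree with the original ones at $s=0$.

We make estimates for as long as
$$\begin{gathered}|\nu_i|\ge1/\theta\ \ (4\le i\le r),\qquad |\varphi_i|\le2\pi/3\ \ (4\le i\le r+1),\\ |(z_2/z_2(0))^d-1|\le\tfrac12,\qquad |h_1|\le\theta.\end{gathered} \tag{14}$$
These inequalities are strict initially. Again we show that only the last can become an equality.

**Step 1: the moving coordinates.** By (14), $|u_{r-1}|\le\theta$ and $|u_i|\le1$ for $3\le i\le r$. The argument of $\dot z_1=\rho z_r^d$ is constant. Hence, by (1), $\alpha=\arg u_r$ satisfies
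$$\dot\alpha=-(1+1/d)\sin\alpha+\operatorname{Im}u_{r-1},\qquad\alpha(0)=0. \tag{15}$$
It follows that $|\alpha|\le2\theta$. So $\operatorname{Re}u_r\in[\frac12,1]$ and $\dot v/v\in[\frac12,2]$, and therefore
$$\tfrac12(v-v(0))\le\tau\le2v. \tag{16}$$
On the other hand, $\tau\le|z_1|+|c|\le2e^{s/d}$ and $v\ge\theta e^{s/2}/d$. For large $d$ this forces
$$s\le3\log d. \tag{17}$$
Consequently $\log|z_2|,\dots,\log|z_r|$ change by $O((\log d)/d)$, and these moduli are $1+o(1)$.

The function $|c+\tau\xi|$ is convex in $\tau$. By (16), whenever $|z_1|>|c|$,
$$|z_1|^{\displaystyle\cdot}\ge\frac v\tau(|z_1|-|c|)\ge\tfrac12(|z_1|-|c|).$$
Thus, for $\kappa\in\{6,b\}$ and large $d$,
$$|z_1|^d\ge e^\kappa|c|^d\quad\Longrightarrow\quad\operatorname{Re}u_1\ge\tfrac d2(1-e^{-\kappa/d})\ge\kappa/3. \tag{18}$$
Once $|z_1|^d\ge e^6|c|^d$, this inequality persists and $(\log|h_1|)^{\displaystyle\cdot}\ge1$. Before that time, $|h_1|\le e^6\theta^{r-4}e^{-s/2}$. Hence $\int|h_1|\,ds\le2\theta$.

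Since $\dot z_2=h_1\dot z_1$, we have the identity
$$\big((d+1)z_2-z_1h_1\big)^{\displaystyle\cdot}=z_1h_1u_r .$$
As $|z_1|\le2$, integration gives $(d+1)|z_2-z_2(0)|\le8\theta$. Therefore
$$(z_2/z_2(0))^d=1+O(\theta). \tag{19}$$

**Step 2: the other coordinates.** By (1) and (19), for $4\le i\le r$,
$$(\log\nu_i)^{\displaystyle\cdot}=U_{i-1}-U_{i-2}+O(\theta|U_3|+1/d). \tag{20}$$
The imaginary part is a formula for $\dot\varphi_i$. By (15), that formula also holds for $i=r+1$.

Put $\Delta_i=\big|U_i-|U_i|\big|$ and $E_i=\Delta_i/|\nu_i|$, with $\Delta_{r+1}=E_{r+1}=0$. For $4\le i\le r+1$, the number $U_{i-1}$ is within $E_i$ of $|U_{i-1}|e^{-\sqrt{-1}\,\varphi_i}$. So, almost everywhere,
$$|\varphi_i|^{\displaystyle\cdot}\le-|U_{i-1}||\sin\varphi_i|+E_i+\Delta_{i-2}+C(\theta|U_3|+1/d). \tag{21}$$
Since $|\varphi_i|\le2\pi/3$, we also have $\Delta_{i-1}\le2|U_{i-1}||\sin\varphi_i|+E_i$. Hence
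$$|\varphi_i|^{\displaystyle\cdot}\le-\tfrac12\Delta_{i-1}+\tfrac32\theta\Delta_i+\Delta_{i-2}+C(\theta|U_3|+1/d).$$

Sum these inequalities with the weights defining $\Lambda_i$. For $k>i$, the coefficient of $\Delta_{k-1}$ is at most $8^{i-k}(-\frac12+12\theta+\frac18)<0$. The coefficient of $\Delta_{i-1}$ is at most $-\frac38$. Also $\Delta_{i-2}\le2\theta|U_{i-1}|$ and $|U_3|\le|U_{i-1}|$. We obtain
$$\dot\Lambda_i\le-\tfrac13\Delta_{i-1}+C(\theta|U_{i-1}|+1/d)\qquad(4\le i\le r+1). \tag{22}$$

Let $4\le i\le r$. Since $\operatorname{Re}U_{i-1}+\Delta_{i-1}\ge|U_{i-1}|$, (20) and (22) give
$$\dot M_i\ge(1-C\theta)|U_{i-1}|-C/d\ge-C/d .$$
Next we differentiate $\Theta_i$. By (22) at index $i+1$, the term $3\dot\Lambda_{i+1}/|\nu_i|$ cancels the term $E_i$ in (21). The derivative of $1/|\nu_i|$ is controlled by (20), and $\Lambda_{i+1}<3$. This gives
$$\dot\Theta_i\le-|U_{i-1}|\big(|\sin\varphi_i|-C\theta\big)+C/d .$$
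When $\Theta_i\ge\frac32$ we have $\frac32-9\theta\le|\varphi_i|\le2\pi/3$, so $\dot\Theta_i\le C/d$.

By (17), throughout the path,
$$M_i\ge\log(1/\theta)+2^{\,i-r+1}-o(1),\qquad \Theta_i\le2-2^{\,i-r-2}+o(1). \tag{23}$$
By (19), (23) and $|\alpha|\le2\theta$, all inequalities in (14) except the last stay strict. The path stays in a compact set on which $z_2,\dots,z_r\ne0$, and it is regular because $\nu_r\ne1$. By (17) it reaches $|h_1|=\theta$.

**Step 3: the endpoint.** There $|z_1|^d\ge\theta\ge e^b|c|^d$ and $|z_1|=1+o(1)$. By (18), $\nu_1=u_1/u_r$ and $\tau$ satisfy
$$|\nu_1|\ge b/3,\qquad|\arg\nu_1|\le\pi/2+2\theta<7/4,\qquad \tau\ge|z_1|-|c|\ge\frac b{2d}. \tag{24}$$
To prove (R1), relabel $z_2,\dots,z_r,z_1$ as $z_1,\dots,z_r$. We check that the inequalities (11) and (12) then hold strictly, keeping the old labels in the computation.

* For the new index $r$, (12) follows from (24).
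* Let $5\le i\le r$, with new index $i-1$. The angle $\varphi_{r+1}$ is replaced by $\arg\nu_1$. This lowers $M_i$ by at most $\frac34\,8^{i-r}$, while its lower bound drops by $2^{i-r}$. It raises $\Theta_i$ by at most $6\theta\,8^{i-r}$, while its upper bound rises by $2^{i-r-3}$. So (23) suffices.
* The new $h_1$ is the old $h_2$. We have $u_3/u_1=h_1h_2z_1/z_3$, with $|u_3|\le2\theta^{r-3}$ and $|u_1|\ge1/\theta$. Hence $|h_2|\le3\theta^{r-3}<\theta^{r-4}$.
* In the last condition of (11), each bound gains $d^{-1/2}$. The quantity bounded changes by $O((\log d)/d)$.

This proves (R1).

By (16) and (24), $\theta e^{2s}/d\ge v\ge b/(4d)$. Hence $|z_r|^d\ge e^{s/2}\ge(b/4\theta)^{1/4}>1/\theta$. So $|z_1|>1$, which is (R4).

Both crossings are positive. Indeed, $(\log|h_r|)^{\displaystyle\cdot}\ge1-\theta$ at the start and $(\log|h_1|)^{\displaystyle\cdot}\ge1$ at the end.

**Step 4: expansion.** Parametrize a trace through the initial point by $\arg h_r$, and lift it to an integral curve of $J_{r,d}$. Write $\partial$ for the derivative in this parameter. Then $\partial\log z_r=\sqrt{-1}/\big(d(1-1/\nu_r)\big)$, so
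$$\partial c=h_r\,\partial z_r=\frac{\sqrt{-1}\,\xi\,v(0)}{1-1/\nu_r},\qquad\partial\arg\xi=1+O(1/d).$$
By (13), whether or not $\tau$ depends on the parameter,
$$\operatorname{Im}(\bar\xi\,\partial z_1)\ge\tfrac12(v(0)+\tau)>0 .$$
Since $\bar\xi\dot z_1$ is real and positive, the family has rank two. This completes (R2).

At the endpoint, (24) gives
$$|\partial\arg h_1|=\frac{d\,|\partial z_1|}{|z_1|}\,|1-1/\nu_1|\ge\frac{d\cdot\tau}{4}\ge\frac b8>1 .$$
This is (R3), where traces in $K_j$ are measured by $\arg h_j$. Proposition 3 follows. ∎

## 5. Proof of Theorem A

Both families of paths are defined by rules that make sense for any nearby field $\widetilde V$. In Section 3 the rule is $\dot z=\widetilde V/(2\widetilde Vf)$, and in Section 4 it is (13). The paths stop at transverse crossings, so they vary continuously with $\widetilde V$ in the $C^1$ topology. By compactness of $K$, properties (R1)–(R3) persist. Proposition 2 and Lemma 1 now give part 1.

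Next we add variables. Suppose that $J_{r,d}$ has one of our cyclic returns. Consider
$$V(z,\zeta)=(J_{r,d}(z),Q(\zeta)),$$
where $Q$ is any homogeneous field of degree $d$. Replace $K_j$ by
$$\{[z:\zeta]:[z]\in K_j,\ \|\zeta\|\le\eta|z_j|\},$$
and use the same functions $\rho$ as before.

Along a path, $\zeta$ changes by at most a constant times $\eta^d|z_j(\text{start})|$. By (R4) and compactness, (R1) holds for small $\eta$. The projection $[z:\zeta]\mapsto[z]$ is a local biholomorphism on the leaves concerned, so (R2) and (R3) also hold. As above, these properties persist under all small perturbations of $V$. The resulting minimal set lies where $\|\zeta\|/\|z\|$ is as small as we wish.

Take $r,d_0$ from Proposition 3 and put $N_0=\max(r,14d_0+13)$. By Propositions 2 and 3, for each $d\ge2$ there is $r(d)\le N_0$ such that $J_{r(d),d}$ has a cyclic expanding return.

If $n+1\ge kN_0$, let $V$ be the direct sum of $k$ copies of $J_{r(d),d}$ and the zero field on the remaining coordinates. Apply the preceding argument to each copy. Every field near $V$ has $k$ exceptional minimal sets, lying close to $k$ disjoint linear subspaces. This proves part 2. ∎

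## 6. Proof of Theorem B

We use two results.

**Gehlawat** [G, Theorem 6.1 and Section 8]. *Let $d\ge2$ and $p=d+1$. There is a smooth positive function $H$ on $\mathbb C^3\setminus\{0\}$, with $H(\mu z)=|\mu|^pH(z)$ for $\mu\in\mathbb C^*$, such that along $J_{3,d}$ every zero of $H_t$ satisfies $H_{t\bar t}>|H_{tt}|$. The point $e_1=(1,0,0)$ is such a zero.*

This $H$ is a regularization of $\sum|z_i|^{d+1}$.

**Berndtsson and Sibony** [BS]; see also [FS2]. *For a foliation by curves of $\mathbb P^n$ with finite singular set, the closure of every leaf supports a directed positive $dd^c$-closed current of mass one.*

**Lemma 4.** *Let $V(z,\zeta)=(J_{3,d}(z),Q(\zeta))$, with $Q$ homogeneous of degree $d$, and put*
$$T_\eta=\{[z:\zeta]:z\neq0,\ \|\zeta\|\le\eta H(z)^{1/p}\}.$$
*For every small $\eta>0$ there is a neighbourhood $O$ of $[e_1:0]$ such that, for all $\widetilde V$ near $V$, every leaf of $\widetilde V$ meeting $O$ lies in the compact set $T_\eta$.*

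*Proof.* Let $f=\log H(z)$. The function $\Psi=|f_t|^2H^{-2(d-1)/p}$ is defined on $\mathbb P^2$. Along the flow (5) we have $\dot f=1$ and
$$(|f_t|^2)^{\displaystyle\cdot}=f_{t\bar t}+\operatorname{Re}\big(f_{tt}\overline{f_t}/f_t\big).$$
Hence
$$\dot\Psi\ge H^{-2(d-1)/p}\big(f_{t\bar t}-|f_{tt}|\big)-\frac{2(d-1)}p\,\Psi .$$
The right side is continuous on $\mathbb P^2$ and positive on $\{\Psi=0\}$. So $\dot\Psi>0$ on $\{\Psi=c\}$ for every small $c>0$.

On the integral curve through $(e_1,0)$, the function $f$ has a nondegenerate minimum at that point. Choose a small embedded disc $\{|t|\le t_0\}$ in this curve, on whose boundary $f>f(e_1)$ and $f_t\ne0$. Fix a small $c>0$ with $\Psi>c$ on that boundary.

Put $S=T_\eta\cap\{\Psi\ge c\}$. On $S\cap\partial T_\eta$, the derivative of $\log(\|\zeta\|/H^{1/p})$ is at most $-1/p+C'\eta^{d-1}$, with $C'$ independent of $\eta$. So for small $\eta$ the flow points strictly inward on both faces of $S$. It follows that $S$ is forward invariant under the flow of $\widetilde V/(2\widetilde Vf)$ for all $\widetilde V$ near $V$. This flow also satisfies $\dot f=1$.

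Let $\widetilde V$ be near $V$ and let $o$ be near $(e_1,0)$. In the integral curve of $\widetilde V$ through $o$, the disc $D=\{|t|\le t_0\}$ is embedded and lies over $T_\eta$. Its boundary lies over $S$ and satisfies $f>f(o)$.

Lift $D$ to the universal cover $\mathcal R$ of this integral curve, which is a topological plane. The forward flow moves $\partial D$ through loops $\Gamma_s$, $s\ge0$. These loops lie over $S$, and $f>f(o)+s$ on $\Gamma_s$. They therefore avoid $o$ and wind once around it.

Let $y\in\mathcal R$ and join it to $o$ by a path. Since $f$ is bounded on this path, $\Gamma_s$ misses it for large $s$, and then winds once around $y$. Thus either $y\in D$, or some loop $\Gamma_s$ passes through $y$. In both cases $y$ lies over $T_\eta$.

Leafwise paths lift to integral curves, so $\mathcal R$ projects onto the whole leaf of $[o]$. The lemma follows. ∎

Let $k=\lfloor(n+1)/3\rfloor$. Let $V$ be the direct sum of $k$ copies of $J_{3,d}$ and the zero field on the remaining coordinates. Apply Lemma 4 to each copy, with $\eta$ so small that the $k$ sets $T_\eta$ are disjoint. Since $n\ge3$, each of them is a proper closed subset of $\mathbb P^n$.

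Take any $\widetilde V$ near $V$ with finite singular set. A dense leaf would meet $O$ and hence lie in $T_\eta$, which is impossible. Each of the $k$ sets $T_\eta$ contains a leaf closure, and so supports a directed positive $dd^c$-closed current of mass one. This proves Theorem B. ∎
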